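\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\CM}{\mathcal{M}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chiorb}{\chi^{\mathrm{orb}}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Euler characteristic of gonality loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

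\begin{document}

\begin{abstract}
We find the $S_n$-equivariant Euler characteristic of the space of all
degree $d$ maps from $n$-pointed genus $g$ curves to the line. We deduce a
formula for the locus of $d$-gonal curves in $\CM_g$ when $g>(d-1)^2$, and
show that for every $d\ge3$ the Euler characteristic of this locus is
asymptotic to $-(d-1)^{2g}/(4d^2g^3)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $g,d\ge 2$. Consider the locus $\CG_{g,d}\subset\CM_g$ of smooth complex
curves of gonality at most $d$, that is, of curves carrying a nonconstant
rational function of degree at most $d$. Consider also the Hurwitz space
$\CH_{g,d}$ of degree $d$ maps from a smooth connected genus $g$ curve to
$\PP^1$, with arbitrary ramification, up to isomorphisms of the source and of
the target. If $\CX$ is one of these spaces, we write $\CX^{[n]}$ for the
coarse moduli space of its objects with $n$ distinct labeled points on the
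genus $g$ curve, and put
$$
E(\CX)=\sum_{n=0}^{\infty}\chi^{S_n}(\CX^{[n]})\in\mathbb{Q}[[p_1,p_2,\ldots]].
$$
Here $\chi^{S_n}$ is the Frobenius characteristic of the virtual
representation $\sum_i(-1)^iH^i(\CX^{[n]})$ and the $p_j$ are power sums. The
constant term of $E(\CX)$ is the topological Euler characteristic $\chi(\CX)$
of the coarse space. The Euler characteristic of $\CM_g$ was found by Harer
and Zagier \cite{HZ}. We study the same problem for the gonality
stratification of $\CM_g$.

\begin{theorem}
\label{main}
\textup{(a)} For all $g,d\ge2$ the series $E(\CH_{g,d})$ is given by the
closed formula \eqref{eq:H}.

\textup{(b)} If $g>(d-1)^2$, then
\begin{equation}
\label{eq:main}
E(\CG_{g,d})=\sum_{m=2}^{d}\Big(M_{\lfloor d/m\rfloor}\,E(\CH_{g,m})
+\eta_{\lfloor d/m\rfloor}\,T_{g,m}
+\sum_{\alpha}c_{\lfloor d/m\rfloor}(\alpha)\,L_{g,m}(\alpha)\Big).
\end{equation}
The series $L_{g,m}(\alpha)$ and $T_{g,m}$ are given by \eqref{eq:L} and
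\eqref{eq:T}, and the integers $M_e,\eta_e$ by \eqref{eq:Meta}. The rational
numbers $c_e(\alpha)$ are defined by \eqref{eq:c} and do not depend on $g$.
\end{theorem}

The index $\alpha$ runs over a finite set of topological types of
automorphisms of curves of genus at most $(d/2-1)^2$. We evaluate all the
constants $c_e(\alpha)$ needed for $d\le5$. If $d$ is prime, they cancel in the
difference $E(\CG_{g,d})-E(\CG_{g,d-1})$, which equals $E(\CH_{g,d})$. So in
the range $g>(d-1)^2$ the answer is fully explicit for the curves of gonality
four and for the curves of any prime gonality. For the other values of $d$ the
formula contains finitely many constants that we do not evaluate. They do not
affect the leading term.

\begin{corollary}
\label{cor:asym}
For every $d\ge 3$,
$$
\chi(\CG_{g,d})\sim-\frac{(d-1)^{2g}}{4d^2g^3}\qquad\text{as }g\to\infty,
$$
and the same holds for the locus of gonality exactly $d$. In particular, the
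odd-degree rational cohomology of these loci grows at least exponentially
with $g$.
\end{corollary}

The series $E(\CG_{g,2})$ and $E(\CM_g)$ were computed by Gorsky
\cite{GoHyp,Go}. The cohomology of the trigonal locus was determined in genus
$3$ by Looijenga \cite{Lo}, in genus $4$ by Tommasi \cite{To} and in genus $5$
by Zheng \cite{Zh5}, after a point count of Wennink \cite{We}. Zheng \cite{Zh}
also proved that it is tautological in degrees below about $g/4$, and
Corollary \ref{cor:asym} shows that this range contains only a small part of
it. The \emph{orbifold} Euler characteristic of the space of covers of a fixed
curve was identified with the Gross--Taylor series \cite{GT} by Cordes, Moore
and Ramgoolam \cite{CMR}. The closest recent work is that of Costantini,
Giacchetto, M\"oller, Sauvaget and Schmitt \cite{CGMSS}, who found the orbifold
Euler characteristics of strata of differentials, including the spaces of
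functions with prescribed zeros and poles. The number $\chiorb(\CH_{g,d})$,
which is one term of \eqref{eq:H}, can also be obtained by summing over their
strata. To our knowledge, the topological Euler characteristic of $\CG_{g,d}$
in large genus was not known for any $d\ge3$, even asymptotically.

There are two further sections. Section \ref{sec:covers} deals with a fixed
curve and an automorphism of it. Theorem \ref{th:Z} counts the covers to which
this automorphism lifts, and is an equivariant version of the formula of
\cite{CMR}. Section \ref{sec:moduli} applies it to the rotations of $\PP^1$,
which gives Theorem \ref{main}(a). A curve can have many pencils of degree at
most $d$, so part (b) needs one more step. This is a M\"obius inversion over
the subfields of the function field, made finite by Proposition
\ref{prop:support}.

\section{Equivariant counts of covers}
\label{sec:covers}

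For a constructible function $\phi$ on a Deligne--Mumford stack $\CX$ of finite
type over $\CC$ with coarse space $X$, we write
$\int_{\CX}\phi=\int_X\phi(x)|\Aut(x)|^{-1}d\chi$. Thus
$\chiorb(\CX)=\int_{\CX}1$. These integrals satisfy the Fubini formula, in
which the fibers are regarded as stacks (see \cite{Jo}).

Put $N_j=t^{-j}(1+p_j)$. Let $C$ be a smooth projective curve, possibly
disconnected, with an automorphism $\tau$ of finite order. If $C_j$ is the set
of points whose $\tau$-orbit has length $j$, we set
$$
w(C,\tau)=\prod_jN_j^{\chi(C_j)/j}=t^{-\chi(C)}\prod_j(1+p_j)^{\chi(C_j)/j}.
$$
By \cite[Theorem 2.5]{Go}, if a finite group $A$ acts on $C$, the sum of the
equivariant Euler characteristics of the ordered configuration spaces of $C$
modulo $A$ is the average of $\prod_j(1+p_j)^{\chi(C_j)/j}$ over $\tau\in A$.
Integrating this over a family $\CX$ of genus $g$ curves, as is done in
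\cite{Go} for $\CM_g$, we get
\begin{equation}
\label{eq:inertia}
t^{2g-2}E(\CX)=\int_{I\CX}w(C,\tau),
\end{equation}
where $I\CX$ is the stack of objects of $\CX$ equipped with an automorphism.

We need two classical facts on characters. For a class function $W$ on a
finite group $G$ and an irreducible representation $R$, let
$\langle W,R\rangle=|G|^{-1}\sum_{y\in G}W(y)\Tr_R(y)$. The content and the
hook length of a box of a Young diagram are denoted by $c(\square)$ and
$h(\square)$.

\begin{lemma}[{\cite[Appendix A]{LZ}, \cite[Chapter I, Appendix B]{Ma}}]
\label{lem:char}
\textup{(a)} Let $V$ be a closed connected oriented surface with finitely many
points removed. Let $y_i$ be positive loops around them and $W_i$ class
functions on $G$. Then
$$
\frac1{|G|}\sum_{\rho:\pi_1(V)\to G}\prod_iW_i(\rho(y_i))
=\sum_R\Big(\frac{\dim R}{|G|}\Big)^{\chi(V)}\prod_i\langle W_i,R\rangle.
$$

\textup{(b)} The irreducible representations $R$ of
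$G=(\ZZ/\ell)\wr S_m$ are indexed by tuples of diagrams
$(\lambda_\zeta)_{\zeta^\ell=1}$ of total size $m$, and
$\dim R/|G|=\prod_\zeta\prod_{\square\in\lambda_\zeta}(\ell h(\square))^{-1}$.
Suppose that $W(y)$ is the product of factors $W_{a,u}$ over the cycles of $y$,
where $a$ is the length of the cycle and $u\in\ZZ/\ell$ is its cycle product.
Then $\langle W,R\rangle=\prod_\zeta s_{\lambda_\zeta}$, where the Schur
function $s_{\lambda_\zeta}$ is evaluated by sending the $a$th power sum to
$\ell^{-1}\sum_u\zeta^uW_{a,u}$.
\end{lemma}

\begin{definition}
\label{def:spec}
Fix integers $k,\ell\ge1$ and an $\ell$th root of unity $\zeta$, and write
$(a,b)$ for the greatest common divisor. For $i,c\in\ZZ$ put
$$
\beta_i=\frac1\ell\sum_{u\in\ZZ/\ell}\zeta^uN_{(k\ell,\,i-ku)},\qquad
\omega(c)=\frac{\ell(\beta_0+c)}{N_{k\ell}}
=1+\sum_{u\ne0}\zeta^u\frac{N_{k\cdot(\ell,u)}}{N_{k\ell}}+\frac{\ell c}{N_{k\ell}}.
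$$
Let $\omega_\lambda=\prod_{\square\in\lambda}\omega(c(\square))$. For
$\nu\in\ZZ$ let $s_\lambda^{(\nu)}$ be the value of $s_\lambda$ when the $a$th
power sum is sent to $\beta_{a\nu}$.
\end{definition}

Note that $\omega(c)\equiv1\pmod{t^k}$. By the hook-content formula,
\begin{equation}
\label{eq:hookcontent}
s_\lambda^{(0)}=\omega_\lambda\prod_{\square\in\lambda}\frac{N_{k\ell}}{\ell h(\square)}.
\end{equation}

Let $D$ be a smooth connected projective curve with an automorphism $\sigma$
of order $k$. Let $S\subset D$ be a finite invariant set containing all orbits
of length less than $k$, and put $U=(D\setminus S)/\sigma$. The group $H_1(U)$
is free, so the monodromy $H_1(U)\to\langle\sigma\rangle=\ZZ/k$ lifts to a
homomorphism $\nu:H_1(U)\to\ZZ$. Let $\nu_1,\ldots,\nu_s$ be its values on the
positive loops around the punctures of $U$.

By a \emph{pair over} $(D,\sigma)$ we mean a finite map $f:C\to D$ from a
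smooth projective curve, together with an automorphism $\tau$ of $C$ such that
$f\tau=\sigma f$. Choose a union $B$ of $\kappa$ orbits in $D\setminus S$ and
define
$$
Z_\sigma(\kappa)=\sum_{(f,\tau)}\frac{x^{\deg f}\,w(C,\tau)}{|\Aut(f,\tau)|}.
$$
The sum runs over the isomorphism classes of pairs unramified outside
$S\cup B$, and $C$ may be disconnected or empty. Let $F_\sigma(\kappa)$ be the
part of this sum with $C$ connected. The wreath products in the next proof
appear for the same reason as in Mednykh's enumeration of nonequivalent
coverings \cite{Me}.

\begin{theorem}
\label{th:Z}
In the notation of Definition \ref{def:spec},
\begin{equation}
\label{eq:Z}
Z_\sigma(\kappa)=\prod_{\ell\ge1}\ \prod_{\zeta^\ell=1}\ \sum_\lambda
x^{\ell|\lambda|}\big(s_\lambda^{(0)}\big)^{\chi(U)}
s_\lambda^{(\nu_1)}\cdots s_\lambda^{(\nu_s)}\,\omega_\lambda^{\kappa-\chi(U)}.
\end{equation}
If $\Psi_r$ is the substitution $x\mapsto x^r$, $t\mapsto t^r$,
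$p_j\mapsto p_{rj}$ and $\mu$ is the M\"obius function, then
\begin{equation}
\label{eq:F}
F_\sigma(\kappa)=\sum_{r\ge1}\frac{\mu(r)}r\,
\Psi_r\log Z_{\sigma^r}\big((k,r)\kappa\big),
\end{equation}
where the same set $S$ is used for all powers of $\sigma$.
\end{theorem}

\begin{proof}
Let $V=U\setminus(B/\sigma)$, so that $\chi(V)=\chi(U)-\kappa$. By the Riemann
existence theorem a pair is determined by the fiber $\widetilde\Phi$ of
$C\to D/\sigma$ over a point of $V$. This is a finite set with commuting
actions of $\pi_1(V)$ and $\tau$, and with an equivariant map to $\ZZ/k$, on
which $y\in\pi_1(V)$ acts by adding $\nu(y)$ and $\tau$ acts by adding $1$. Let
$\Phi$ be the preimage of $0$. It has $\deg f$ elements and is preserved by
$z=\tau^k$ and by $\rho(y)=y\tau^{-\nu(y)}$. Since
$\widetilde\Phi=\bigsqcup_{i=0}^{k-1}\tau^i\Phi$, the groupoid of pairs is
equivalent to the groupoid of finite sets $\Phi$ with a permutation $z$ and a
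homomorphism $\rho$ from $\pi_1(V)$ to the centralizer of $z$. If $z$ has
$m_\ell$ cycles of length $\ell$, this centralizer is
$\prod_\ell(\ZZ/\ell)\wr S_{m_\ell}$.

Let us compute $w(C,\tau)$ in these terms. Over each point of $V$ there are
$m_\ell$ orbits of $\tau$ of length $k\ell$. Hence the preimage of $V$
contributes $\prod_\ell N_{k\ell}^{m_\ell\chi(V)}$. The points of $C$ over a
puncture with loop $y$ are the orbits of $y$ on $\widetilde\Phi$. Take a cycle
of $\rho(y)$ in $(\ZZ/\ell)\wr S_{m_\ell}$ of length $a$, and write
$\rho(y)^a=z^{-u}$ on it. The corresponding orbit of $\langle y,\tau\rangle$ on
$\widetilde\Phi$ is a torsor for the abelian group with generators $y,\tau$ and
relations $\tau^{k\ell}=1$, $y^a=\tau^{a\nu(y)-ku}$. Its quotient by $y$ is a
single $\tau$-orbit of length $(k\ell,a\nu(y)-ku)$. So this cycle contributes
$N_{(k\ell,\,a\nu(y)-ku)}$. For the $\kappa$ punctures coming from $B$ we have
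$\nu(y)=0$.

The sum over $(\Phi,z,\rho)$ therefore factors over $\ell$, and Lemma
\ref{lem:char} applies to each factor. It gives a product over $\ell$ and
$\zeta$ of the sums over $\lambda$ of
$$
x^{\ell|\lambda|}
\Big(\prod_{\square\in\lambda}\frac{N_{k\ell}}{\ell h(\square)}\Big)^{\chi(U)-\kappa}
\big(s_\lambda^{(0)}\big)^{\kappa}s_\lambda^{(\nu_1)}\cdots s_\lambda^{(\nu_s)}.
$$
By \eqref{eq:hookcontent} this proves \eqref{eq:Z}.

Every pair is uniquely a disjoint union of pairs in which $\tau$ is transitive
on the components. Such a pair with $r$ components, one of which is marked, is
the same thing as a connected pair $(C_0,\tau^r)$ over $(D,\sigma^r)$, and
$w(C,\tau)=\Psi_rw(C_0,\tau^r)$. The set $B$ consists of $(k,r)\kappa$ orbits
of $\sigma^r$. Hence
$\log Z_\sigma(\kappa)=\sum_rr^{-1}\Psi_rF_{\sigma^r}((k,r)\kappa)$, and
M\"obius inversion gives \eqref{eq:F}.
\end{proof}

We denote by $[\,\cdot\,]_{g,m}$ the coefficient of $x^mt^{2g-2}$. As
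$\omega_\lambda\equiv1\pmod t$, the expression $[F_\sigma(\kappa)]_{g,m}$ is a
polynomial in $\kappa$. We may therefore substitute any value for $\kappa$ in
\eqref{eq:Z} and \eqref{eq:F}, and differentiate in $\kappa$. Write
\begin{equation}
\label{eq:binom}
[F_\sigma(\kappa)]_{g,m}=\sum_j\binom{\kappa}{j}a_j.
\end{equation}
By inclusion and exclusion, $t^{2g-2}a_j$ is the weighted count of connected
pairs of genus $g$ and degree $m$ whose branch locus outside $S$ is exactly a
given union of $j$ orbits. The space of $j$-element subsets of $U$ has Euler
characteristic $\binom{\chi(U)}{j}$, so we obtain the following.

\begin{corollary}
\label{cor:L}
The integral of $t^{2-2g}w(C,\tau)$ over all connected pairs of genus $g$ and
degree $m$ over $(D,\sigma)$ depends only on the topological type $\alpha$ of
$(D,\sigma)$. It equals
\begin{equation}
\label{eq:L}
L_{g,m}(\alpha)=[F_\sigma(\chi(U))]_{g,m}.
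\end{equation}
\end{corollary}

For $D=\PP^1$ the sums over diagrams can be reduced to sums over hooks. The
next identity is a form of the action of Macdonald's difference operator on the
Cauchy kernel \cite[Chapter VI, \S3]{Ma}, and we include a proof. We abbreviate
the hook $(a-i,1^i)$ to $a|i$.

\begin{lemma}
\label{lem:hook}
For two alphabets $X,Y$ and a variable $v$,
$$
\frac{\sum_\lambda s_\lambda(X)s_\lambda(Y)\sum_{\square\in\lambda}v^{c(\square)}}
{\sum_\lambda s_\lambda(X)s_\lambda(Y)}
=\sum_{a\ge1}\sum_{i,j=0}^{a-1}(-1)^{i+j}s_{a|i}(X)s_{a|j}(Y)\,v^{a-1-i-j}.
$$
\end{lemma}

\begin{proof}
We may take $X=(x_1,\ldots,x_n)$. Define $g_a$ by
$\sum_ag_a(X)z^a=\prod_i(1-x_iz)/(1-vx_iz)$. The Pieri rule gives
$g_a=(v-1)\sum_{i=0}^{a-1}(-1)^is_{a|i}v^{a-1-i}$ for $a\ge1$. Let $\Delta$ be
the Vandermonde determinant and $\theta_i$ the substitution $x_i\mapsto vx_i$.
The operator
$$
\Theta=\Delta^{-1}\circ\sum_i\theta_i\circ\Delta=\sum_iA_i\theta_i,\qquad
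A_i=\prod_{j\ne i}\frac{vx_i-x_j}{x_i-x_j},
$$
acts on $s_\lambda(X)$ by the scalar
$$
\sum_iv^{\lambda_i+n-i}=\frac{v^n-1}{v-1}
+v^{n-1}(v-1)\sum_{\square\in\lambda}v^{c(\square)}.
$$
The partial fraction expansion
$\prod_j(v-x_jz)/(1-x_jz)=1+(v-1)\sum_iA_i/(1-x_iz)$ shows that
$(v-1)\sum_iA_ix_i^a$ equals $v^n-1$ for $a=0$ and $v^{n-a}g_a(X)$ for $a\ge1$.
Hence the Cauchy kernel
$\Pi=\sum_\lambda s_\lambda(X)s_\lambda(Y)=\prod_{i,j}(1-x_iy_j)^{-1}$
satisfies
$$
\frac{\Theta\Pi}{\Pi}=\sum_iA_i\sum_{a\ge0}g_a(Y)x_i^a
=\frac{v^n-1}{v-1}+\sum_{a\ge1}\frac{v^{n-a}g_a(X)g_a(Y)}{v-1}.
$$
It remains to compare the two computations of $\Theta\Pi$.
\end{proof}

\section{Hurwitz spaces and gonality loci}
\label{sec:moduli}

From now on $g\ge2$, and $\varphi$ denotes the Euler function.

\begin{theorem}
\label{th:H}
The series $E(\CH_{g,d})$ is the coefficient of $t^{2g-2}$ in
\begin{equation}
\label{eq:H}
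\sum_{r\ell a=d}\ \sum_{k\ge1}\ \sum_{\zeta^\ell=1}\frac{\mu(r)\varphi(k)}{2k}\,
\Psi_r\Big(\sum_{i,j=0}^{a-1}(-1)^{i+j}
s^{(1)}_{a|i}\,s^{(-1)}_{a|j}\,\log\omega(a-1-i-j)\Big).
\end{equation}
Only the terms with $k\le 2g+2d-2$ contribute.
\end{theorem}

\begin{proof}
The stack $I\CH_{g,d}$ parametrizes a genus zero curve $D$ with an automorphism
$\sigma$ of finite order, together with a connected pair over $(D,\sigma)$. We
evaluate \eqref{eq:inertia} by projecting to the data of $D$, $\sigma$ and the
branch locus. The branch locus has at least three points. Recall that
$\chi(\CM_{0,n})=(-1)^{n-3}(n-3)!$. We regard a root of unity as a rotation of
$\PP^1$, and we take $S=\{0,\infty\}$, so that $\chi(U)=0$.

First let $\sigma=1$. Let $t^{2g-2}b_n$ be the weighted count of the pairs with
a given branch locus of $n$ points. Then
$[F_1(\kappa)]_{g,d}=\sum_{n\ge3}\binom{\kappa+2}{n}b_n$, and the contribution
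to $E(\CH_{g,d})$ is
$$
\sum_{n\ge3}\frac{(-1)^{n-3}(n-3)!}{n!}\,b_n=\frac12[F_1'(0)]_{g,d}.
$$

Now let $\sigma$ have order $k>1$. We order its two fixed points, at the cost
of a factor $1/2$. Then $\sigma$ becomes a root of unity, and the remaining
changes of coordinate form the group $\CC^*$. The stack of unions of $j\ge1$
orbits in $\CC^*$, up to scaling, has orbifold Euler characteristic
$$
\frac{\chi(\CM_{0,j+2})}{k\,j!}=\frac{(-1)^{j-1}}{kj}
=\frac1k\cdot\frac{d}{d\kappa}\binom{\kappa}{j}\Big|_{\kappa=0}.
$$
By \eqref{eq:binom}, $\sigma$ contributes $[F'_\sigma(0)]_{g,d}/(2k)$. Summing
over all roots of unity and using \eqref{eq:F}, we see that $E(\CH_{g,d})$ is
the coefficient $[\,\cdot\,]_{g,d}$ of
\begin{equation}
\label{eq:roots}
\sum_\sigma\frac{F_\sigma'(0)}{2\ord\sigma}
=\sum_r\frac{\mu(r)}r\Psi_r\sum_\sigma\frac{(\log Z_{\sigma^r})'(0)}{2\ord\sigma^r}
=\sum_r\mu(r)\Psi_r\sum_\sigma\frac{(\log Z_{\sigma})'(0)}{2\ord\sigma}.
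\end{equation}
The last equality holds because the map $\sigma\mapsto\sigma^r$ is $r$-to-one.

For $\sigma$ of order $k$ we have $(\nu_1,\nu_2)=(q,-q)$ with $q$ prime to $k$,
and we may choose $q$ prime to $d!$ as well. For $\ell\le d$ the substitution
$u\mapsto qu$ shows that $\beta_{qi}$ for the root $\zeta$ equals $\beta_i$ for
the root $\zeta^q$. So up to degree $d$ the product \eqref{eq:Z} is unchanged
if we replace $q$ by $1$, and the $\varphi(k)$ roots of order $k$ contribute
equally. Thus
$$
(\log Z_\sigma)'(0)=\sum_{\ell,\zeta}
\frac{\sum_\lambda x^{\ell|\lambda|}s^{(1)}_\lambda s^{(-1)}_\lambda
\sum_{\square\in\lambda}\log\omega(c(\square))}
{\sum_\lambda x^{\ell|\lambda|}s^{(1)}_\lambda s^{(-1)}_\lambda}.
$$
We apply the linear map $v^c\mapsto\log\omega(c)$ to Lemma \ref{lem:hook} and
obtain \eqref{eq:H}.

Finally, $(k\ell,\pm a-ku)$ divides $\ell a$, so $s_\lambda^{(\pm1)}$ has a
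pole of order at most $\ell|\lambda|$ at $t=0$. Since $\log\omega(c)$ is
divisible by $t^k$, the terms of \eqref{eq:H} with a given $k$ are divisible by
$t^{k-2d}$. This proves the last assertion, and also justifies the
rearrangement in \eqref{eq:roots}.
\end{proof}

\begin{remark}
\label{rem:orb}
The pairs with $\tau=1$ give the term $r=k=\ell=1$. Putting $p_j=0$ and
$N=t^{-1}$, we find that $\chiorb(\CH_{g,d})$ is the coefficient of $t^{2g-2}$
in
$$
\frac12\sum_{i,j=0}^{d-1}(-1)^{i+j}\binom{d-1}i\binom{d-1}j
\binom{N+i}d\binom{N+j}d\log\big(1+(i+j+1-d)t\big).
$$
\end{remark}

We turn to the loci $\CG_{g,d}$. Let $D$ be a smooth connected projective curve
of any genus with an automorphism $\sigma$ of finite order. Let $Q_m(D,\sigma)$
be the space of $\sigma$-invariant subfields of index $m$ in $\CC(D)$ containing
$\CC$. Its points are the maps $D\to D'$ of degree $m$, up to isomorphism of
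$D'$, such that $\sigma$ descends to an automorphism $\sigma'$ of $D'$. Put
$\delta_e(D)=1$ if $D$ has gonality at most $e$, and $\delta_e(D)=0$ otherwise.

\begin{definition}
For $e\ge1$ we define integers $\eps_e(D,\sigma)$ by the recursion
\begin{equation}
\label{eq:eps}
\delta_e(D)=\sum_{m=1}^e\ \int_{Q_m(D,\sigma)}
\eps_{\lfloor e/m\rfloor}(D',\sigma')\,d\chi,
\end{equation}
in which the term $m=1$ is $\eps_e(D,\sigma)$.
\end{definition}

When the genus of $D$ and the order of $\sigma$ are fixed, the spaces
$Q_m(D,\sigma)$ form a family of finite type. By induction on $e$, the function
$\eps_e$ is constructible and the integrals are defined.

\begin{proposition}
\label{prop:support}
Suppose that $\eps_e(D,\sigma)\ne0$. Then $\CC(D)$ is generated by functions of
degree at most $e$, and the genus of $D$ is at most $(e-1)^2$.
\end{proposition}

\begin{proof}
We prove the first assertion by induction on $e$. Let $K$ be the subfield
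generated over $\CC$ by the functions of degree at most $e$. It is
$\sigma$-invariant. Suppose that $K\ne\CC(D)$. By the induction hypothesis,
every subfield of index $m\ge2$ at which the integrand of \eqref{eq:eps} is
nonzero lies in $K$. If $K=\CC$, there are no such subfields, and
$\eps_e(D,\sigma)=\delta_e(D)=0$. Otherwise $K=\CC(D_0)$ has index $m_0$ with
$2\le m_0\le e$. The terms of \eqref{eq:eps} with $m\ge2$ then add up to the
right hand side of \eqref{eq:eps} for $D_0$ and $\lfloor e/m_0\rfloor$. So their
sum is $\delta_{\lfloor e/m_0\rfloor}(D_0)=1=\delta_e(D)$, and again
$\eps_e(D,\sigma)=0$.

For the second assertion, take a chain $K_1\subset K_2\subset\cdots$ ending at
$\CC(D)$, where $K_i=\CC(f_1,\ldots,f_i)$ and $1\le\deg f_i\le e$. Let $g_i$ be
the genus of $K_i$, and put $e_i=e/[\CC(D):K_i]\ge1$. We claim that
$g_i\le(e_i-1)^2$. This is clear for $i=1$. If $a=[K_{i+1}:K_i]$, then
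$[K_{i+1}:\CC(f_{i+1})]\le e_{i+1}=ae_i$. Castelnuovo's inequality
\cite[Theorem 3.11.3]{St} gives
$$
g_{i+1}\le ag_i+(a-1)(ae_i-1)\le a(e_i-1)(ae_i-1)+(a-1)(ae_i-1)=(e_{i+1}-1)^2.
\qedhere
$$
\end{proof}

Let $M_e$ be the Mertens function, and define integers $\eta_e$ recursively:
\begin{equation}
\label{eq:Meta}
M_e=\sum_{r\le e}\mu(r),\qquad \eta_1=0,\qquad
\sum_{m=1}^e\eta_{\lfloor e/m\rfloor}\sum_{a\mid m}a=1\quad(e\ge2).
\end{equation}

\begin{lemma}
\label{lem:small}
If $D$ has genus zero, then $\eps_e(D,\sigma)=M_e$. If $D$ has genus one and
$\sigma$ is a translation, then $\eps_e(D,\sigma)=\eta_e$.
\end{lemma}

\begin{proof}
In the first case a torus $\CC^*$ containing $\sigma$ acts on $Q_m(D,\sigma)$.
Its only fixed point is the map $z\mapsto z^m$, so $\chi(Q_m(D,\sigma))=1$. The
claim follows by induction from the identity
$\sum_{m\le e}M_{\lfloor e/m\rfloor}=1$.

In the second case the translations act on $Q_m(D,\sigma)$ and preserve the
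integrand of \eqref{eq:eps}. A map to a rational curve is ramified, so its
stabilizer is finite and its orbit has Euler characteristic zero. These maps do
not contribute. The other maps are the quotients by the subgroups of order $m$.
There are $\sum_{a\mid m}a$ of them, and $\sigma$ descends to a translation of
each. Hence \eqref{eq:eps} becomes the recursion in \eqref{eq:Meta}.
\end{proof}

In all other cases the group $\Aut(D,\sigma)$ is finite. In each genus these
$(D,\sigma)$ have finitely many topological types $\alpha$, and those of type
$\alpha$ form a Deligne--Mumford stack $\CM_\alpha$. We put
\begin{equation}
\label{eq:c}
c_e(\alpha)=\int_{\CM_\alpha}\eps_e(D,\sigma).
\end{equation}
By Proposition \ref{prop:support}, this number vanishes if the genus of $\alpha$
exceeds $(e-1)^2$. Let $\sigma_k$ be a translation of order $k$ of an elliptic
curve, for which we take $S=\emptyset$ in Theorem \ref{th:Z}. Let $J(k)$ be the
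number of elements of order $k$ in $(\ZZ/k)^2$. We put
\begin{equation}
\label{eq:T}
T_{g,m}=-\frac1{12}\sum_{k=1}^{2g-2}\frac{J(k)}k\,[F'_{\sigma_k}(0)]_{g,m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is Theorem \ref{th:H}. By \eqref{eq:inertia},
$$
t^{2g-2}E(\CG_{g,d})=\int_{I\CM_g}\delta_d(C)\,w(C,\tau).
$$
We expand $\delta_d(C)$ by \eqref{eq:eps}. Since $g>(d-1)^2$, the term $m=1$
vanishes by Proposition \ref{prop:support}. By the Fubini formula, the term with
a given $m\ge2$ is the integral of $\eps_e(D,\sigma)w(C,\tau)$, where
$e=\lfloor d/m\rfloor$, over the stack of all $(D,\sigma)$ together with a
connected pair of genus $g$ and degree $m$ over it. We split this stack into
three parts.

The part where $D$ has genus zero is $I\CH_{g,m}$. By Lemma \ref{lem:small} it
contributes $M_eE(\CH_{g,m})$ to $E(\CG_{g,d})$. The part where
$\Aut(D,\sigma)$ is finite contributes $\sum_\alpha c_e(\alpha)L_{g,m}(\alpha)$
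by Corollary \ref{cor:L}.

In the remaining part $D$ has genus one and $\sigma$ is a translation of some
order $k$. The branch locus $B$ consists of $j\ge1$ orbits, and $jk\le2g-2$. The
stack of such triples $(D,\sigma,B)$ maps to $\CM_{1,1}$ by taking the Jacobian,
and $\chiorb(\CM_{1,1})=-1/12$. Each fiber consists of $J(k)$ copies of the stack
of $j$-element subsets of $D/\sigma$ modulo the translations of $D$. The latter
has orbifold Euler characteristic $(-1)^{j-1}/(kj)$. By \eqref{eq:binom} and
Lemma \ref{lem:small}, this part contributes $\eta_eT_{g,m}$.
\end{proof}

\begin{remark}
For $d\le5$ only $e\le2$ occurs in \eqref{eq:main}. We have $M_1=\eta_2=1$,
$M_2=\eta_1=0$ and $c_1(\alpha)=0$. The numbers $c_2(\alpha)$ involve only curves
of genus one with a rotation $\sigma$. There is one such type of order $2$, and
there are two types of each of the orders $3$, $4$, $6$. Here
$\eps_2(D,\sigma)=1-|\mathrm{Pic}^2(D)^\sigma|$, which gives the following values:
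$$
\begin{array}{c|cccc}
\ord\sigma&2&3&4&6\\ \hline
\chiorb(\CM_\alpha)&-1/48&1/18&1/8&1/6\\
\eps_2(D,\sigma)&-3&-2&-1&0\\
c_2(\alpha)&1/16&-1/9&-1/8&0
\end{array}
$$
If we keep only the pairs with $\tau=1$, the same proof computes
$\chiorb(\CG_{g,d})$, and only the types with $\sigma=1$ are needed. All curves of
genus $h=2,3,4$ have gonality at most $3$. So for these types
$c_3(\alpha)=\chiorb(\CM_h)-\chiorb(\CH_{h,2})-\chiorb(\CH_{h,3})$. By \cite{HZ}
and Remark \ref{rem:orb}, the three values are $1/120$, $25/2016$ and $1/45$. This
makes $\chiorb(\CG_{g,d})$ explicit for $d\le7$ and $g>(d-1)^2$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:asym}]
Put $p_j=0$. As $d\ge3$, we can choose $R$ with $1/(d-1)<R<1$ such that
$$
\gamma=\max\big((d-2)R,\ R+(d-2)R^2\big)<1.
$$
All factors $\Psi_r\omega(c)$ that enter \eqref{eq:main} satisfy
$r\ell(|c|+1)\le d$. The polynomial
$$
\Psi_r\omega(c)-1=\sum_{u\ne0}\zeta^ut^{rk(\ell-(\ell,u))}+\ell c\,t^{rk\ell}
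$$
is thus a sum of at most $d-1$ nonconstant monomials with coefficients of modulus
one. Unless $r=k=\ell=1$, at most one of them is linear. If $r=k=\ell=1$, the
polynomial is $ct$. Therefore $|\Psi_r\omega(c)-1|\le\gamma$ on the disc
$|t|\le R$, except when $r=k=\ell=1$ and $c=\pm(d-1)$. Apart from this exception,
the inverse and the logarithm of $\Psi_r\omega(c)$ are holomorphic on the disc and
bounded uniformly in $k$.

The exception occurs only in two terms of the formula \eqref{eq:H} for
$\CH_{g,d}$. We estimate all the other terms by Cauchy's inequality on the circle
$|t|=R$. In \eqref{eq:H} the factors $s_{a|i}^{(\pm1)}$ are polynomials in $t^{-1}$
whose degrees and coefficients are bounded uniformly in $k$, and $k\le2g+2d-2$.
The coefficient of $x^m$ in $F'_{\sigma_k}(0)$ is a linear combination of
boundedly many logarithms $\log\Psi_r\omega(c)$ with bounded coefficients, and
$J(k)\le k^2$. For each of the finitely many types $\alpha$, the coefficient of
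$x^m$ in $F_\sigma(\chi(U))$ is a rational function with no poles in $0<|t|\le R$,
by \eqref{eq:hookcontent}. So these terms contribute $O(g^2R^{-2g})$ in total.

The two exceptional terms are exchanged by $t\mapsto-t$. Put $b=2g+2d-2$ and
$y=1+(d-1)t$. By Remark \ref{rem:orb} the two terms together contribute the
coefficient of $t^b$ in
$$
\frac1{(d!)^2}\prod_{i=1}^{d-1}(1+it)^2\cdot\log y.
$$
The polynomial in front of the logarithm equals $y^2/(d^2(d-1)^{2d-2})$ plus
higher powers of $y$. For $b>n$ the coefficient of $t^b$ in $y^n\log y$ is
$(-1)^{b-n-1}(d-1)^b\,n!\,(b-n-1)!/b!$. As $b$ is even, we conclude that
$$
\chi(\CG_{g,d})=-\frac{2(d-1)^{2g}}{d^2b^3}\big(1+O(g^{-1})\big).
$$
This is the first assertion. The second follows because $\chi(\CG_{g,d-1})$ is of
smaller order; for $d=3$ it equals $\chi(\CG_{g,2})=1$.
\end{proof}

\begin{example}
Let $d=3$ and $p_j=0$. By Theorem \ref{th:H}, $\chi(\CH_{g,3})$ is the coefficient
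of $t^{2g+4}$ in
\begin{multline*}
\sum_{k\ge1}\frac{\varphi(k)}{2k}\Big(P_1^2\log(1+2t^k)+P_2^2\log(1-2t^k)
-2P_1P_3\log(1+t^k)\\
-2P_2P_3\log(1-t^k)+P_4^2\log(1+2t^{2k})+2P_3^2\log(1-t^{2k})\Big),
\end{multline*}
where the polynomials $P_i$ depend on $(k,6)$:
$$
\begin{array}{c|cccc}
(k,6)&P_1&P_2&P_3&P_4\\ \hline
1&(1+t)(1+2t)/6&(1-t)(1-2t)/6&(1-t^2)/3&(1+2t^2)/3\\
2&(2+t^2)/3&(t^2-1)/3&(1-t^2)/3&(1+2t^2)/3\\
3&(1+t)/2&(1-t)/2&0&t^2\\
6&1&0&0&t^2
\end{array}
$$
The orbifold Euler characteristic is
$$
\chiorb(\CH_{g,3})=-\frac{4\,(2g-1)!}{9\,(2g+4)!}
\Big(4^g(2g^2-5g+6)+4g^2+17g+12\Big),
$$
and the first topological Euler characteristics are
$$
\begin{array}{c|ccccccccc}
g&2&3&4&5&6&7&8&9&10\\ \hline
\chi(\CH_{g,3})&0&4&-1&2&1&2&-10&16&-43
\end{array}
$$
For $g\ge5$ these are the Euler characteristics of the locus of trigonal curves.
The value for $g=5$ agrees with the point count $q^{11}+q^{10}-q^8+1$ of \cite{We}
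and with \cite{Zh5}. The space $\CH_{3,3}$ parametrizes pointed nonhyperelliptic
curves of genus $3$, so its Euler characteristic is $\chi(\CM_{3,1})-2$. This
agrees with the value $\chi(\CM_{3,1})=6$ of \cite{HZ}.
\end{example}

\end{document}
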